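\documentclass[12pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage{algorithm,algorithmic}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{definition}{Definition}
\newtheorem{assumption}{Assumption}
\newtheorem{condition}{Condition}

\newcommand{\bbR}{\mathbb{R}}
\newcommand{\norm}[1]{\|#1\|}
\newcommand{\lin}[1]{\langle #1\rangle}
\newcommand{\lmin}{\lambda_{\min}}
\newcommand{\bigO}{\mathcal{O}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\diag}{diag}
\newcommand{\x}{\mathbf{x}}
\newcommand{\y}{\mathbf{y}}
\newcommand{\z}{\mathbf{z}}
\newcommand{\s}{\mathbf{s}}
\newcommand{\g}{\mathbf{g}}
\newcommand{\h}{\mathbf{h}}
\newcommand{\e}{\mathbf{e}}
\newcommand{\f}{\mathbf{f}}
\newcommand{\w}{\mathbf{w}}
\newcommand{\va}{\mathbf{a}}
\newcommand{\vb}{\mathbf{b}}
\newcommand{\vr}{\mathbf{r}}
\newcommand{\vu}{\mathbf{u}}
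\newcommand{\vv}{\mathbf{v}}
\newcommand{\tg}{\tilde{\mathbf{g}}}
\newcommand{\A}{\mathbf{A}}
\newcommand{\B}{\mathbf{B}}
\newcommand{\I}{\mathbb{I}}
\newcommand{\M}{\mathbf{M}}
\newcommand{\N}{\mathbf{N}}
\newcommand{\R}{\mathbf{R}}
\newcommand{\T}{\mathbf{T}}
\newcommand{\U}{\mathbf{U}}
\newcommand{\X}{\mathbf{X}}
\newcommand{\Y}{\mathbf{Y}}
\newcommand{\Z}{\mathbf{Z}}
\newcommand{\mH}{\mathbf{H}}
\newcommand{\mO}{\mathbf{O}}
\newcommand{\mP}{\mathbf{P}}
\newcommand{\mS}{\mathbf{S}}

\begin{document}
\title{\Large The Price of Relative Gradient Errors in Newton-Type Methods for Non-Convex Optimization}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We study the search for an $\epsilon$-stationary point of a non-convex function with Lipschitz Hessian when both derivatives are inexact. The Hessian is known up to an error $\delta$, and the gradient up to an adversarial relative error $\theta<1$. We show that the dimension-free deterministic oracle complexity is, up to logarithmic factors,
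\[
\epsilon^{-3/2}\bigl(1+\delta/\sqrt{\epsilon}\bigr)^{\gamma(\theta)},\qquad \gamma(\theta)=\frac{\pi}{2(\pi-\arcsin\theta)}.
\]
With accurate Hessians, the rate $\epsilon^{-3/2}$ therefore survives every relative error below $100\%$. Without Hessians, the optimal exponent moves continuously from $7/4$ to $2$ as $\theta$ goes from $0$ to $1$. In particular, acceleration is weakened by every fixed error and destroyed by none. The upper bound is attained by a Newton-type method with momentum of fractional order. The same exponent governs strongly convex quadratics, whose complexity is $\kappa^{\gamma(\theta)}$ up to logarithms, where $\kappa$ is the condition number.
\end{abstract}

\section{Introduction}
\label{sec:intro}
Consider the problem
\begin{align}
\label{eq:obj}
\min_{\x\in\bbR^d}F(\x), \tag{{\bf P0}}
\end{align}
for a \emph{non-convex} $F$ with Lipschitz continuous Hessian. Given exact derivatives, cubic regularization finds a point with gradient norm at most $\epsilon$ in $\bigO(\epsilon^{-3/2})$ iterations \cite{nesterov2006,cartis2011}, and no method does better \cite{carmon2020}. Xu, Roosta and Mahoney \cite{xu2020} showed that this rate is retained when the Hessian is approximated to a tolerance fixed in advance, for instance by sub-sampling. They kept the gradient exact, and ended their paper with the concern that cheaper gradients might have to be paid for with more iterations.

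We determine this price for the classical model of gradient inexactness, in which the error is at most a fraction $\theta$ of the true gradient \cite{polyak1987,carter1991}. Nothing else is assumed about the error. It may be biased, and it may be chosen by an adversary who knows the algorithm.

Section \ref{sec:notation} fixes notation, Section \ref{sec:background} reviews earlier work, and Section \ref{sec:contributions} describes the results. The algorithm and its analysis are in Section \ref{sec:upper}. Section \ref{sec:lower} proves the matching lower bound and treats convex quadratics. Section \ref{sec:conclusion} lists what remains open.

\subsection{Notation and Definitions}
\label{sec:notation}
Vectors and matrices are set in bold, and $\I$ is the identity. We write $\norm{\cdot}$ for the Euclidean and spectral norms, and $\norm{\cdot}_*$ for the nuclear norm. The letters $c$ and $C$ denote positive constants that depend only on $\theta$ and may change between occurrences. They can be chosen uniformly when $\theta$ stays away from $1$. An \emph{oracle call} is one evaluation of $F$, of an approximate gradient, or of an approximate Hessian. As in \cite{xu2020}, values of $F$ are exact, and the target is the following.

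\begin{definition}[$(\epsilon_g,\epsilon_H)$-Optimality]
A point $\x$ is $(\epsilon_g,\epsilon_H)$-optimal for \eqref{eq:obj} if $\norm{\nabla F(\x)}\le\epsilon_g$ and $\lmin(\nabla^2F(\x))\ge-\epsilon_H$.
\end{definition}

Throughout, $L$ is the Lipschitz constant of the Hessian, $K$ bounds its norm, and $\Delta$ bounds the initial optimality gap. The natural units of curvature and of decrease at accuracy $\epsilon$ are
\[
\nu\triangleq\sqrt{L\epsilon},\qquad E\triangleq\epsilon^{3/2}/\sqrt L=\nu^3/L^2=\epsilon^2/\nu .
\]

\subsection{Background and Related Work}
\label{sec:background}

\subsubsection{Inexact Hessians}
With exact gradients and no Hessians, accelerated methods need $\bigO(\epsilon^{-7/4})$ calls; see \cite{carmon2017}, and \cite{lilin2023} for the removal of logarithms. Zhou \cite{zhou2026} proved that this is optimal for deterministic methods, and Zhang et al.\ \cite{zhang2026} extended the lower bound to randomized ones. Adil, Bullins, Sidford and Zhang \cite{adil2025} interpolated between the first- and second-order rates. With Hessians of error $\delta\ge\nu$, their method uses $(\Delta/E)(\delta/\nu)^{1/2}$ exact gradients, up to logarithms.

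\subsubsection{Inexact Gradients}
Gradient descent and trust-region methods converge under relative errors \cite{polyak1987,carter1991,deklerk2017}, and adaptive sampling rules are designed to enforce this condition \cite{byrd2012}. Faster rates have required more. The $\epsilon^{-3/2}$ analyses of inexact cubic regularization ask for a gradient error of the order of the squared step length \cite{cartis2018} or of the final tolerance \cite{yao2021}. Li and Wright \cite{liwright2023} allow a constant relative error, with the rate $\epsilon^{-2}$.

Momentum is known to be fragile in this model. Its robustness has been studied with tools from control theory \cite{lessard2016,gannot2022}. For strongly convex problems, accelerated rates have been established when $\theta=\bigO(\kappa^{-1/2})$ \cite{kornilov2023}. In the related setting of variable preconditioning, the conjugate gradient method can be made as slow as steepest descent \cite{knyazev2007}. We are not aware of an earlier result that, for a fixed $\theta>0$, improves the exponents of gradient descent without Hessians, or rules out the exponents of acceleration.

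\subsection{Contributions}
\label{sec:contributions}
We work under the following requirement on the approximate gradient $\tg$ and the symmetric approximate Hessian $\mH$.

\begin{condition}[Inexact Derivatives]
\label{cond:inexact}
For some $0\le\theta<1$ and $0\le\delta\le K$, every answer of the oracle satisfies
\[
\norm{\tg(\x)-\nabla F(\x)}\le\theta\norm{\nabla F(\x)},\qquad \norm{\mH(\x)-\nabla^2F(\x)}\le\delta .
\]
\end{condition}

The second inequality is the one that the sub-sampling schemes of \cite{xu2020} guarantee with high probability. The choice $\mH=0$, $\delta=K$ gives Hessian-free methods. For $\theta\ge1$ the oracle could always return $\tg=0$.

Theorems \ref{thm:upper} and \ref{thm:lower} show that, up to logarithmic factors, the number of oracle calls that is necessary and sufficient for a deterministic method to reach $\norm{\nabla F(\x)}\le\epsilon$ is
\begin{align}
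\label{eq:main}
\frac{\Delta\sqrt L}{\epsilon^{3/2}}\left(1+\frac{\delta}{\sqrt{L\epsilon}}\right)^{\gamma(\theta)},\qquad \gamma(\theta)\triangleq\frac{\pi}{2(\pi-\arcsin\theta)}\in[1/2,1).
\end{align}
Our method attains this bound and returns an $(\epsilon,\nu+2\delta)$-optimal point.

\subsubsection{Consequences of the Bound}
If $\delta=\bigO(\nu)$, the rate is $\epsilon^{-3/2}$ for every $\theta<1$. So accurate curvature compensates for very crude gradients. For Hessian-free methods, the optimal rate is $\epsilon^{-(3+\gamma(\theta))/2}$:
\[
\begin{array}{c|ccccc}
\theta & 0 & 1/2 & 1/\sqrt2 & \sqrt3/2 & \to1\\ \hline
\gamma(\theta) & 1/2 & 3/5 & 2/3 & 3/4 & \to1\\
\text{exponent of }1/\epsilon & 7/4 & 9/5 & 11/6 & 15/8 & \to2
\end{array}
\]
At $\theta=0$ we recover the rates of \cite{adil2025,zhou2026}. Theorem \ref{thm:quadratic} gives the complexity $\kappa^{\gamma(\theta)}$ for strongly convex quadratics. Hence no deterministic method keeps the rate $\sqrt\kappa$ under a fixed relative error. On quadratics it is kept, up to logarithms, for errors as large as $1/\log\kappa$.

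\subsubsection{Origin of the Exponent}
A relative error $\theta$ can rotate the gradient by the angle $\alpha=\arcsin\theta$. A quadratic then appears to the algorithm as a linear system with eigenvalues in a sector of half-angle $\alpha$, and $\gamma(\theta)$ is the exponent of polynomial approximation near the corner of that sector. Conversely, averaging past gradients with weights that grow like $j^{\beta-1}$ in their age $j$ produces a phase lag of at most $\beta\pi/2$. The choice $\beta=1/\gamma(\theta)$ leaves exactly the margin $\alpha$. The endpoints $\beta=1$ and $\beta=2$ correspond to gradient descent and the heavy ball method.

Several ingredients are classical. A fractional integrator with constant phase margin is Bode's ideal loop \cite{bode1945}, and our weights are a damped version of those in \cite{lubich1986}. Conformal maps are the standard tool for iterations with complex spectra \cite{eiermann1985}, and stability margins were linked to optimal methods for quadratics in \cite{ugrinovskii2023}. Converting the failure of a convex method into a direction of negative curvature goes back to \cite{carmon2017}, and proximal steps with relative error to \cite{solodov1999}. Our hard function is a chain in the style of \cite{carmon2020}, with blocks as links as in \cite{zhou2026}.

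\section{Algorithms and Convergence Analysis}
\label{sec:upper}
We use the following regularity assumption.

\begin{assumption}[Hessian Regularity]
\label{ass:reg}
$F$ is twice differentiable, $F(\x_0)-\inf F\le\Delta$, and for all $\x,\y\in\bbR^d$,
\[
\norm{\nabla^2F(\x)-\nabla^2F(\y)}\le L\norm{\x-\y},\qquad \norm{\nabla^2F(\x)}\le K .
\]
\end{assumption}

Set
\[
\ell\triangleq\log(e+K/\nu),\qquad \eta\triangleq c_*/\ell,\qquad \bar\theta\triangleq\theta+14\eta,\qquad \beta\triangleq1/\gamma(\bar\theta)\in(1,2),
\]
where $c_*>0$ is sufficiently small in terms of $\theta$. The constants $C$ in Lemmas \ref{lem:bounded}--\ref{lem:decrease} do not depend on $c_*$, so we may use inequalities such as $C\eta\le1$. In particular, $\theta+15\eta\le(1+\theta)/2$.

\subsection{Fractional Averaging}
\label{sec:averaging}
For $\sigma\in(0,1)$, define weights $p_j\geq 0$ by
\begin{align}
\label{eq:weights}
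p(\xi)=\sum_{j\ge0}p_j\xi^j\triangleq\left(\frac{\sigma}{1-(1-\sigma)\xi}\right)^{\beta}.
\end{align}
They form a negative binomial distribution. Since $\beta>1$, it is the convolution of a geometric distribution with another probability distribution. Therefore
\begin{align}
\label{eq:pfacts}
p_0=\sigma^\beta,\qquad \sum_jp_j=1,\qquad \sum_jjp_j\le2/\sigma,\qquad \max_jp_j\le\sigma .
\end{align}
Let $\mS$ be the $m\times m$ lower shift matrix, and let $\mP\triangleq p(\mS)$. Thus $\mP$ is lower triangular with entries $p_{t-s}$, it is invertible, and $\norm{\mP}\le1$. Put $\bar c\triangleq(1-\bar\theta^2)^{1/2}$.

\begin{lemma}[Finite-Horizon Certificate]
\label{lem:certificate}
For every $m$ there is a matrix $\mO$ with $\norm{\mO}\le1$ such that $\N\triangleq(\I+\bar c\,\mO)\mP^{-1}$ satisfies $\N+\N^T\succeq0$.
\end{lemma}
\begin{proof}
Let $\Z=\mP^{-1}$. For $|\xi|\le1$, the number $1-(1-\sigma)\xi$ has positive real part, so $|\arg(1/p(\xi))|\le\beta\pi/2=\pi-\arcsin\bar\theta$. Hence $|1/p(\xi)+a|\ge\bar\theta a$ for every $a>0$. Von Neumann's inequality for the contraction $\mS$ gives $\norm{(\Z+a\I)^{-1}}\le1/(\bar\theta a)$, that is,
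\[
\norm{\Z\y}^2+2a\lin{\y,\Z\y}+\bar c^2a^2\norm{\y}^2\ge0\qquad\text{for all }\y\in\bbR^m.
\]
For $\y\ne0$, the choice $a=\norm{\Z\y}/(\bar c\norm{\y})$ yields
\begin{align}
\label{eq:sector}
\lin{\y,\Z\y}+\bar c\norm{\Z\y}\norm{\y}\ge0 .
\end{align}
By the minimax theorem, with $\X$ ranging over positive semi-definite matrices of unit trace,
\[
\max_{\norm{\mO}\le1}\min_{\X}\tr\bigl((\I+\bar c\,\mO)\Z\X\bigr)=\min_{\X}\bigl\{\tr(\Z\X)+\bar c\norm{\Z\X}_*\bigr\}.
\]
We show that the expression in braces is non-negative, using a decomposition from \cite{fuchs1995}. By continuity we may assume $\X\succ0$. Put $\Y=\X^{1/2}$ and $\T=\Y^{-1}(\X\Z^T\Z\X)^{1/2}\Y^{-1}$. Then $\T\X\T=\Y\Z^T\Z\Y$ and $\tr(\T\X)=\norm{\Z\X}_*$. Let $\e_i$ be an orthonormal eigenbasis of $\T$, with eigenvalues $t_i>0$, and let $\y_i=\Y\e_i$. We have $\sum_i\y_i\y_i^T=\X$ and $\norm{\Z\y_i}=t_i\norm{\y_i}$. Consequently
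\[
\sum_i\norm{\Z\y_i}\norm{\y_i}=\sum_it_i\lin{\e_i,\X\e_i}=\norm{\Z\X}_* .
\]
Summing \eqref{eq:sector} over the $\y_i$ completes the proof.
\end{proof}

Fix such an $\mO$, and write $(\N+\N^T)/2=\sum_{i=1}^m\w_i\w_i^T$. These objects depend only on $m$, $\sigma$ and $\bar\theta$, and are obtained from a linear matrix inequality without any oracle call.

We apply them to sequences $\h=(\h_0,\dots,\h_{m-1})$ of vectors in $\bbR^d$. An $m\times m$ matrix acts on the time index and a $d\times d$ matrix acts on each term, so the two actions commute. A single vector is identified with a constant sequence. For a fixed integer $n\ge m$, put
\[
(\h,\h')\triangleq\frac1n\sum_{t<m}\lin{\h_t,\h'_t},\qquad |\h|\triangleq(\h,\h)^{1/2}.
\]
The \emph{probes} of $\h$ are the $m$ vectors $\vv_i=\sum_t(\w_i)_t(\mP\h)_t$. The next lemma requires convexity only along these known directions.

\begin{lemma}[Robustness Inequality]
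\label{lem:robust}
Let $\A$ be symmetric, $\mu,\tau>0$, $\z=\mP\h$ and $\vu=\mu(\I+\A/\tau)\h$. If every probe of $\h$ satisfies $\lin{\vv_i,\A\vv_i}\ge-\nu\norm{\vv_i}^2$, then
\[
|\vu+\A\z|\ge\bar\theta|\A\z|-2\sqrt{\mu\nu}\,|\h| .
\]
\end{lemma}
\begin{proof}
Since $\norm{\mO}\le1$, we have $|\vu|^2+\bar c^2|\A\z|^2\ge2\bar c\,(\mO\vu,\A\z)$. Therefore
\[
|\vu+\A\z|^2-\bar\theta^2|\A\z|^2\ge2\bigl((\I+\bar c\,\mO)\vu,\A\z\bigr)=2\mu\bigl(\N\z,(\A+\A^2/\tau)\z\bigr).
\]
The matrix $\A+\A^2/\tau$ is symmetric, so $\N$ may be replaced by its symmetric part. The right side thus equals
\[
\frac{2\mu}{n}\sum_i\lin{\vv_i,(\A+\A^2/\tau)\vv_i}\ge-\frac{2\mu\nu}{n}\sum_i\norm{\vv_i}^2=-2\mu\nu\,(\N\z,\z).
\]
Finally, $(\N\z,\z)=((\I+\bar c\,\mO)\h,\mP\h)\le2|\h|^2$. Hence $\bar\theta^2|\A\z|^2\le|\vu+\A\z|^2+4\mu\nu|\h|^2$, which implies the claim.
\end{proof}

\subsection{Newton-Type Method with Inexact Gradient and Hessian}
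\label{sec:method}
To \emph{test} a vector $\vv\ne0$ at $\x$, evaluate $F$ at the two points $\x\pm(\nu/L)\vv/\norm{\vv}$. The test \emph{succeeds} if one of the values is at most $F(\x)-E/3$, and the corresponding point is then called a \emph{successful test point}. The zero vector fails by convention. If $\vv\neq0$ and $\lin{\vv,\nabla^2F(\x)\vv}\le-\nu\norm{\vv}^2$, Taylor's theorem bounds the smaller value by $F(\x)-E/2+E/6$. Hence
\begin{align}
\label{eq:test}
\text{the test of $\vv$ fails}\quad\Longrightarrow\quad\lin{\vv,\nabla^2F(\x)\vv}\ge-\nu\norm{\vv}^2 .
\end{align}

Algorithm \ref{alg:outer} is the outer iteration. Unless it stops or finds negative curvature in $\mH$, it calls Algorithm \ref{alg:inner}, which averages regularized Newton directions with the weights \eqref{eq:weights}.

\begin{algorithm}[htb]
\caption{Newton-Type Method with Inexact Gradient and Hessian}
\label{alg:outer}
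\begin{algorithmic}[1]
\STATE {\bf Input:} $\x_0$, tolerance $\epsilon$, constants $\theta,\delta,K,L$
\FOR{$k=0,1,\ldots$}
\STATE Obtain $\tg_0=\tg(\x_k)$ and $\mH=\mH(\x_k)$
\IF{$\lmin(\mH)<-(\nu+\delta)$}
\STATE Test an eigenvector for $\lmin(\mH)$, and let $\x_{k+1}$ be a successful test point
\ELSIF{$\norm{\tg_0}\le(1-\theta)\epsilon$}
\STATE Return $\x_k$
\ELSE
\STATE Let $\x_{k+1}$ be the output of Algorithm \ref{alg:inner} on $(\x_k,\tg_0,\mH)$
\ENDIF
\ENDFOR
\end{algorithmic}
\end{algorithm}

\begin{algorithm}[htb]
\caption{Step by Fractional Averaging}
\label{alg:inner}
\begin{algorithmic}[1]
\STATE {\bf Input:} $\x$, $\tg_0$, $\mH$
\STATE $\mu=\norm{\tg_0}^2/(\eta^6E)$,\quad $\tau=(\mu+\delta)/\eta$,\quad $\M=(\I+\mH/\tau)^{-1}$
\STATE $\sigma=(\eta\mu/\tau)^{1/\beta}$,\quad $n=\lceil\eta^{-6}/\sigma\rceil$,\quad $r=\eta^{-5}\norm{\tg_0}/\mu$,\quad $\s_0=0$
\FOR{$m=1,\ldots,n$}
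\STATE $\h_{m-1}=-\M\tg_{m-1}/\mu$,\quad $\s_m=\sum_{j=1}^mp_j\h_{m-j}$
\STATE If $m=n$ or $\norm{\s_m}>r$, leave the loop; otherwise obtain $\tg_m=\tg(\x+\s_m)$
\ENDFOR
\STATE $\z=\mP\h$,\quad $\bar\z=m^{-1}\sum_{t<m}\z_t$
\STATE At $\x$, test the probes of $\h$, the probes of $\h-\bar\z$, and $\bar\z$
\STATE {\bf Output:} a successful test point if there is one, and $\x+\bar\z$ otherwise
\end{algorithmic}
\end{algorithm}

The test in line 5 of Algorithm \ref{alg:outer} always succeeds, by \eqref{eq:test} and Condition \ref{cond:inexact}. In the next three lemmas we fix a call of Algorithm \ref{alg:inner} \emph{in which all tests fail}, and write
\[
\A=\nabla^2F(\x),\quad \g=\nabla F(\x),\quad G=\norm{\g},\quad \omega=Lr^2/2,\quad \va=\g+\A\z,\quad \vu=\mu(\I+\A/\tau)\h .
\]
We have $(1-\theta)G\le\norm{\tg_0}\le2G$ and $\norm{\tg_0}>(1-\theta)\epsilon$. Substituting the parameters gives
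\begin{align}
\label{eq:small}
\nu\le C\eta^6\mu,\qquad \omega\le C\eta^2G,\qquad Lr\le C\eta^7\mu .
\end{align}
In particular, $\mH\succeq-(\mu+\delta)\I=-\eta\tau\I$. Together with $\delta\le\eta\tau$, this yields
\begin{align}
\label{eq:precond}
\norm{\M}\le2,\qquad \norm{(\I+\A/\tau)\M-\I}=\norm{(\A-\mH)\M}/\tau\le2\eta,\qquad \norm{\A\M}\le2\tau .
\end{align}

We first show that all perturbations amount to a slightly larger relative error, and that the inner iterates stay bounded.

\begin{lemma}[Bounded Inner Iterates]
\label{lem:bounded}
For all $t<m$,
\begin{align}
\label{eq:relative}
\norm{\vu_t+\va_t}\le(\theta+13\eta)\norm{\va_t}+2\omega .
\end{align}
Moreover, $|\va|+|\vu|+\mu|\h|\le CG/\eta$, $m=n$, and $\norm{\bar\z}\le r$.
\end{lemma}
\begin{proof}
Let $\f_t=\nabla F(\x+\s_t)$, so that $\norm{\tg_t}\le2\norm{\f_t}$. We have $\norm{\s_t}\le r$ and $\z_t-\s_t=p_0\h_t=-(\eta/\tau)\M\tg_t$. By Taylor's theorem and \eqref{eq:precond},
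\[
\norm{\f_t-\va_t}\le\omega+4\eta\norm{\f_t},\qquad \norm{\vu_t+\tg_t}\le4\eta\norm{\f_t}.
\]
The first inequality gives $\norm{\f_t}\le(\norm{\va_t}+\omega)/(1-4\eta)$. With Condition \ref{cond:inexact}, the two together give $\norm{\vu_t+\va_t}\le(\theta+8\eta)\norm{\f_t}+\omega$. Since $(\theta+8\eta)/(1-4\eta)\le\theta+13\eta\le1$, \eqref{eq:relative} follows. We also obtain $|\vu|+\mu|\h|\le C(|\va|+\omega)$.

By \eqref{eq:test}, Lemma \ref{lem:robust} applies to $\h$. Using $\A\z=\va-\g$, \eqref{eq:small} and \eqref{eq:relative},
\[
\bar\theta|\va|-2G-C\eta^3(|\va|+\omega)\le|\vu+\va|\le(\bar\theta-\eta)|\va|+2\omega .
\]
Hence $|\va|\le CG/\eta$, and the same bound holds for $|\vu|$ and $\mu|\h|$. By \eqref{eq:pfacts}, $\sum_jp_j^2\le\sigma$, so
\[
\norm{\s_m}\le\sqrt{\sigma n}\,|\h|\le C\eta^{-4}G/\mu\le r .
\]
The loop therefore ended with $m=n$. Finally, $\norm{\bar\z}\le|\z|\le|\h|\le r$.
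\end{proof}

The inner iterates need not converge, because the adversary can keep them oscillating. However, sustaining an oscillation uses up at least as much of the error budget as the oscillation creates. The mean of the iterates therefore has a relative error of about $\theta$ on its own.

\begin{lemma}[Inexact Proximal Step]
\label{lem:prox}
The gradient $\g^+\triangleq\nabla F(\x+\bar\z)$ satisfies
\[
\norm{\mu\bar\z+\g^+}\le\frac{1+\theta}{2}\norm{\g^+}+C\sqrt\eta\,G .
\]
\end{lemma}
\begin{proof}
Let $\bar\va=\g+\A\bar\z$ and $\bar\vu$ be the means of $\va$ and $\vu$, and put $\va^\circ=\va-\bar\va$ and $\vu^\circ=\vu-\bar\vu$. Let $\chi_t=\sum_{j\le t}p_j\in[0,1]$. By \eqref{eq:pfacts},
\begin{align}
\label{eq:transient}
\frac1n\sum_{t<n}(1-\chi_t)^2\le\frac1n\sum_jjp_j\le2\eta^6 .
\end{align}
The vector $\y\triangleq\mu(\I+\A/\tau)\bar\z$ is the mean of $\mP\vu$, so $\y=n^{-1}\sum_t\chi_{n-1-t}\vu_t$. By \eqref{eq:transient} and Lemma \ref{lem:bounded}, $\norm{\y-\bar\vu}\le C\eta^3|\vu|\le C\eta^2G$.

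Now apply Lemma \ref{lem:robust} to $\h'=\h-\bar\z$. We have $|\h'|\le2|\h|$ and
\[
\mu(\I+\A/\tau)\h'=\vu-\y,\qquad \A(\mP\h')_t=\A(\z_t-\chi_t\bar\z)=\va_t^\circ+(1-\chi_t)(\bar\va-\g).
\]
In the norm $|\cdot|$, these sequences are within $C\eta^2G$ of $\vu^\circ$ and $\va^\circ$, respectively. Also $\sqrt{\mu\nu}\,|\h'|\le C\eta^2G$. Hence $|\vu^\circ+\va^\circ|\ge\bar\theta|\va^\circ|-C\eta^2G$. Squaring this inequality and \eqref{eq:relative}, and using $|\va^\circ|\le|\va|\le CG/\eta$, we get
\[
|\vu^\circ+\va^\circ|^2\ge\bar\theta^2|\va^\circ|^2-C\eta G^2,\qquad |\vu+\va|^2\le\bar\theta^2|\va|^2+C\eta G^2 .
\]
A sequence with mean zero is orthogonal to the constant sequences. Subtracting the first inequality from the second thus gives $\norm{\bar\vu+\bar\va}^2\le\bar\theta^2\norm{\bar\va}^2+C\eta G^2$.

Since $\mu\bar\z=\y-(\mu/\tau)(\bar\va-\g)$ and $\mu/\tau\le\eta$, it follows that
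\[
\norm{\mu\bar\z+\bar\va}\le(\bar\theta+\eta)\norm{\bar\va}+C\sqrt\eta\,G .
\]
The claim follows from $\norm{\g^+-\bar\va}\le\omega$ and $\bar\theta+\eta\le(1+\theta)/2$.
\end{proof}

\begin{lemma}[Change in the Objective]
\label{lem:decrease}
Let $D\triangleq\eta^6E$, $c_0\triangleq(1-\theta)/16$ and $q\triangleq\norm{\g^+}^2/G^2$. Then
\[
F(\x+\bar\z)-F(\x)\le D(C\eta-c_0q).
\]
\end{lemma}
\begin{proof}
The test of $\bar\z$ failed, and $\norm{\bar\z}\le r$. By \eqref{eq:test} and \eqref{eq:small},
\begin{align*}
F(\x+\bar\z)-F(\x)&=\lin{\g^+,\bar\z}-\int_0^1t\lin{\bar\z,\nabla^2F(\x+t\bar\z)\bar\z}\,dt\\
&\le\lin{\g^+,\bar\z}+\Bigl(\frac\nu2+\frac{Lr}{3}\Bigr)\norm{\bar\z}^2\le\frac{\norm{\mu\bar\z+\g^+}^2-\norm{\g^+}^2}{2\mu}.
\end{align*}
For $0<\lambda<1$ we have $(\lambda X+Y)^2\le\lambda X^2+Y^2/(1-\lambda)$. With $\lambda=(1+\theta)/2$, Lemma \ref{lem:prox} bounds the numerator by $C\eta G^2-(1-\theta)\norm{\g^+}^2/2$. It remains to use $D/4\le G^2/\mu\le CD$.
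\end{proof}

A step may thus increase $F$ slightly, but only if it shrinks the gradient. We account for both effects with one potential.

\begin{theorem}[Optimal Complexity of Algorithm \ref{alg:outer}]
\label{thm:upper}
Let $\epsilon>0$. Under Assumption \ref{ass:reg} and Condition \ref{cond:inexact}, Algorithm \ref{alg:outer} returns an $(\epsilon,\nu+2\delta)$-optimal point. It uses at most $C(1+\Delta/E)\ell^6$ approximate Hessians, and at most
\[
C\left(1+\frac{\Delta\sqrt L}{\epsilon^{3/2}}\right)\left(1+\frac{\delta}{\sqrt{L\epsilon}}\right)^{\gamma(\theta)}\ell^{14}
\]
oracle calls in total, in every dimension.
\end{theorem}
\begin{proof}
The guarantee at termination is immediate from Condition \ref{cond:inexact}. Let $\epsilon_0=(1-\theta)\epsilon/2$, and define
\[
\phi(\x)=\log\bigl(1+\norm{\nabla F(\x)}^2/\epsilon_0^2\bigr),\qquad \Phi(\x)=F(\x)+c_0D\,\phi(\x).
\]
We claim that every step decreases $\Phi$ by at least $c_0D/4$.

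For a step to $\x+\bar\z$, we have $b\triangleq G^2/\epsilon_0^2\ge1$, and $\phi$ changes by
\[
\log\frac{1+qb}{1+b}\le\frac{(q-1)b}{1+b}\le q-\frac12 .
\]
By Lemma \ref{lem:decrease}, $\Phi$ changes by at most $D(C\eta-c_0/2)\le-c_0D/4$.

A step to a successful test point decreases $F$ by at least $E/3$, and changes the gradient by at most $K\nu/L=K\epsilon/\nu$. So $\phi$ increases by at most $2\log(1+K\epsilon/(\nu\epsilon_0))\le C\ell$. Since $D\ell\le\eta^5E$, the potential decreases by at least $E/6\ge c_0D/4$. This proves the claim.

We have $\Phi\ge\inf F$. Also $\norm{\nabla F(\x_0)}^2\le2K\Delta=2\epsilon^2(K/\nu)(\Delta/E)$, so $\phi(\x_0)\le C\ell+\Delta/E$. Hence there are at most $C\eta^{-6}(1+\Delta/E)$ iterations. Each uses one Hessian and, if it calls Algorithm \ref{alg:inner}, $\bigO(n)$ further calls. Since $\mu\ge\nu$ and $\beta>1$,
\[
n\le2\eta^{-6}\Bigl(\frac{\mu+\delta}{\eta^2\mu}\Bigr)^{1/\beta}\le2\eta^{-8}(1+\delta/\nu)^{\gamma(\bar\theta)} .
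\]
Finally, $\gamma(\bar\theta)\le\gamma(\theta)+C\eta$, and $(1+\delta/\nu)^{C\eta}\le e^{C\eta\ell}\le C$ because $\delta\le K$.
\end{proof}

\section{Lower Bounds}
\label{sec:lower}
We now show that the exponent in Theorem \ref{thm:upper} cannot be improved. The adversary does not need to vary its errors: it multiplies the true gradient by a fixed matrix. Throughout, $\alpha=\arcsin\theta$ and $\gamma=\gamma(\theta)$.

\subsection{A Quadratic with Rotated Gradients}

\begin{lemma}[Slow Krylov Spaces]
\label{lem:krylov}
Let $\kappa\ge16$ and $k=\lfloor\kappa^\gamma/4\rfloor$. In some dimension $\bigO(k^2)$ there are a symmetric matrix $\A$, a matrix $\R$ and a vector $\vv^*$ such that
\[
\I\preceq\A\preceq(\kappa/\cos\alpha)\I,\qquad \norm{\R-\I}\le\theta,\qquad \norm{\vv^*}\le1,\qquad \norm{\A\vv^*}\le2/\cos\alpha,
\]
and the following holds. With $\B=\R\A$, $\mathcal K_0=\{0\}$ and $\mathcal K_i=\operatorname{span}\{\B\vv^*,\dots,\B^i\vv^*\}$, the distance from $\vv^*$ to $\mathcal K_k$ is at least $1/8$.
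\end{lemma}
\begin{proof}
On the half-plane $\operatorname{Re}w\ge0$, consider
\[
z(w)=\frac{1-\kappa w^{1/\gamma}}{1-w^{1/\gamma}} .
\]
Its only pole is a simple one at $w=1$, it tends to $\kappa$ at infinity, and it vanishes at $w_0=\kappa^{-\gamma}\le1/4$. For real $t$,
\[
z(it)=1+(\kappa-1)\frac{\zeta}{1+\zeta},\qquad\text{where }\zeta=|t|^{1/\gamma}e^{\mp i\alpha}.
\]
The number $\zeta/(1+\zeta)$ lies in the sector $|\arg|\le\alpha$ and has modulus at most $\min\{1,|\zeta|\}$. Since $\kappa|\zeta|=|t/w_0|^{1/\gamma}$ and $1/\gamma\le2$,
\begin{align}
\label{eq:curve}
|\arg z(it)|\le\alpha,\qquad 1\le|z(it)|\le\min\{\kappa,\,2(1+t^2/w_0^2)\}.
\end{align}

Let $\pi_k$ be a polynomial of degree at most $k$ with $\pi_k(0)=1$. The function
\[
\Pi(w)=\pi_k(z(w))\Bigl(\frac{1-w}{1+w}\Bigr)^k\Bigl(1+\frac{w}{w_0}\Bigr)^{-2}
\]
is bounded and analytic in the half-plane, and continuous up to its boundary. Moreover, $\Pi(w_0)\ge(1-2kw_0)/4\ge1/8$. Let $\Omega(dt)=w_0\,dt/(\pi(w_0^2+t^2))$ be the Poisson measure at $w_0$. Let $\Lambda$ be the image of $(1+t^2/w_0^2)^{-2}\,\Omega(dt)$ under $t\mapsto z(it)$. Poisson's formula, the Cauchy--Schwarz inequality and \eqref{eq:curve} give
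\begin{align}
\label{eq:moments}
\int|\pi_k|^2\,d\Lambda\ge|\Pi(w_0)|^2\ge\frac1{64},\qquad \int d\Lambda\le1,\qquad \int|z|^2\,d\Lambda\le4 .
\end{align}
These statements involve only the moments $\int z^i\bar z^j\,d\Lambda$ with $i,j\le k$. By Carath\'eodory's theorem, they remain true for a measure with $J=\bigO(k^2)$ atoms $z_l$, of masses $\Lambda_l$, lying in the closure of the curve $\{z(it)\}$.

Write $z_l=|z_l|e^{i\varphi_l}$ and $a_l=|z_l|/\cos\varphi_l$. Then $1\le a_l\le|z_l|/\cos\alpha$ and $|z_l/a_l-1|=|\sin\varphi_l|\le\theta$. On $\mathbb C^J$, viewed as $\bbR^{2J}$, take
\[
\A=\diag(a_l),\qquad \R=\diag(z_l/a_l),\qquad \vv^*=(\sqrt{\Lambda_l})_l .
\]
Then $\B=\diag(z_l)$, and every element of $\vv^*-\mathcal K_k$ has the form $\pi_k(\B)\vv^*$. All claims now follow from \eqref{eq:curve} and \eqref{eq:moments}.
\end{proof}

\subsection{Non-Convex Problems}
We connect $T$ copies of this quadratic so that each is switched on by the solution of the previous one. Put $\vb=\A\vv^*$ and $\rho=\lin{\vb,\vv^*}$. Since $\norm{\vv^*}\ge1/8$, we have $1/64\le\norm{\vv^*}^2\le\rho\le C$. By Lemma \ref{lem:krylov}, there is a vector $\e\perp\mathcal K_k$ with $\lin{\e,\vv^*}=1$ and $\norm{\e}\le8$.

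Fix smooth, non-decreasing functions $\psi,\varphi:\bbR\to[0,\infty)$ with compactly supported derivatives. We require $\psi=0$ on $(-\infty,0]$, $\psi=1$ on $[1/2,\infty)$, and $\varphi'=1$ on $[-1,1]$. For $\vv=(\vv_1,\dots,\vv_T)$, and with the convention $\vv_0=\vv^*$, define
\[
f(\vv)=\sum_{j=1}^T\Bigl[\frac12\lin{\vv_j,\A\vv_j}-\psi\bigl(\lin{\e,\vv_{j-1}}\bigr)\,\rho\,\varphi\bigl(\lin{\vb,\vv_j}/\rho\bigr)\Bigr].
\]
Let $\R$ act on each block, and put $Q=T(k+1)-1$.

\begin{lemma}[Properties of the Chain]
\label{lem:chain}
There is a constant $C_1$, depending only on $\theta$, such that $f(0)-\inf f\le C_1T$, $\norm{\nabla^2f}\le C_1\kappa$, and $\nabla^2f$ is $C_1$-Lipschitz. Moreover, there are subspaces $\{0\}=\mathcal V_0\subseteq\dots\subseteq\mathcal V_Q$ such that
\[
\R\nabla f(\mathcal V_i)\subseteq\mathcal V_{i+1}\quad(i<Q),\qquad \norm{\nabla f(\vv)}>1/32\quad(\vv\in\mathcal V_Q).
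\]
\end{lemma}
\begin{proof}
We have $f(0)\le0$ and $f\ge-T\rho\sup\varphi$. Each non-quadratic term has derivatives of orders two and three bounded by $C$, and each block occurs in at most two such terms. This gives the first three claims.

The gradient with respect to block $j$ is
\begin{align}
\label{eq:blockgrad}
\nabla_jf=\A\vv_j-\psi\bigl(\lin{\e,\vv_{j-1}}\bigr)\varphi'\bigl(\lin{\vb,\vv_j}/\rho\bigr)\vb-\xi_j\e ,
\end{align}
where $\xi_j\ge0$, and $\xi_j=0$ whenever $\lin{\e,\vv_j}=0$. For $1\le j\le T$ and $0\le i\le k$, let
\[
\mathcal V_{(j-1)(k+1)+i}=\{\vv:\ \vv_j\in\mathcal K_i,\ \vv_l=0\text{ for all }l>j\}.
\]
On this subspace, $\lin{\e,\vv_l}=0$ for all $l\ge j$. By \eqref{eq:blockgrad}, $\nabla_lf=0$ for $l>j$, and $\R\nabla_jf\in\B\mathcal K_i+\operatorname{span}\{\B\vv^*\}\subseteq\mathcal K_{i+1}$. This proves the inclusions.

Let $\vv\in\mathcal V_Q$, so that $\lin{\e,\vv_T}=0$, and let $j$ be the first index with $\lin{\e,\vv_j}<1/2$. Suppose that $\vr=\nabla_jf$ has norm at most $1/32$. With $X=\lin{\vb,\vv_j}/\rho$, \eqref{eq:blockgrad} reads
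\[
\vv_j=\varphi'(X)\vv^*+\xi_j\A^{-1}\e+\A^{-1}\vr .
\]
Put $\lambda=\varphi'(X)+\xi_j/\rho\ge0$. The inner product with $\vb/\rho$ gives $|X-\lambda|=|\lin{\vv^*,\vr}|/\rho\le1/4$. By the Cauchy--Schwarz inequality, $1=\lin{\e,\vv^*}^2\le\rho\lin{\e,\A^{-1}\e}$. So the inner product with $\e$ gives $1/2>\lambda-1/4$. Hence $\lambda<3/4$ and $X\in[-1/4,1]$. But then $\lambda\ge\varphi'(X)=1$, a contradiction.
\end{proof}

\begin{theorem}[Lower Bound for Non-Convex Problems]
\label{thm:lower}
Let $0\le\theta<1$, $C\nu\le\delta\le K$ and $\Delta\ge CE$. For every $N$ there is a dimension $d$ with the following property. Consider any deterministic algorithm on $\bbR^d$ that makes at most $N$ oracle calls, of which fewer than
\[
c\,\frac{\Delta\sqrt L}{\epsilon^{3/2}}\left(\frac{\delta}{\sqrt{L\epsilon}}\right)^{\gamma(\theta)}
\]
are gradient calls. Then there are a function satisfying Assumption \ref{ass:reg} and oracle answers satisfying Condition \ref{cond:inexact} for which its output has gradient norm greater than $\epsilon$. One may take $d$ to be $N$ plus a polynomial in $\Delta/E$ and $\delta/\nu$.
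\end{theorem}
\begin{proof}
We may assume $\x_0=0$. Set
\[
\varrho=\sqrt{32C_1\epsilon/L},\qquad \kappa=\frac{\delta}{\sqrt{32C_1}\,\nu},\qquad T=\Bigl\lfloor\frac{\Delta}{32C_1\epsilon\varrho}\Bigr\rfloor .
\]
Under the hypotheses, $\kappa\ge16$, $T\geq1$ and $Q\ge c(\Delta/E)(\delta/\nu)^\gamma$. For a matrix $\U$ with orthonormal columns, let $F(\x)=32\epsilon\varrho\,f(\U^T\x/\varrho)$. By Lemma \ref{lem:chain}, $F$ satisfies Assumption \ref{ass:reg}, and $\norm{\nabla^2F}\le\delta$. Therefore
\[
\mH(\x)=0,\qquad \tg(\x)=32\epsilon\,\U\R\nabla f(\U^T\x/\varrho)
\]
satisfy Condition \ref{cond:inexact}.

We choose $\U$ while the algorithm runs. After $i$ gradient calls, $\U$ has been defined on $\mathcal V_i$ only. Every later extension is chosen orthogonal to the part of the range already defined and to all points queried up to that moment. This is possible if $d$ exceeds the dimension of the domain of $f$ by $N+1$. The next query point $\x$ then satisfies $\U^T\x\in\mathcal V_i$, and this vector is already determined. So $F(\x)$ is determined as well. If the call asks for a gradient, we extend $\U$ to $\mathcal V_{i+1}$, which determines $\tg(\x)$ by Lemma \ref{lem:chain}.

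Treat the output as a last query point, and complete $\U$ in the same way. After at most $Q$ gradient calls, the output satisfies $\U^T\x\in\mathcal V_Q$. Hence $\norm{\nabla F(\x)}>\epsilon$.
\end{proof}

For $\delta\le C\nu$, the bound \eqref{eq:main} is of order $\Delta/E$. That many calls are needed even with exact derivatives, on a function whose Hessian has norm $\bigO(\nu)$ \cite{carmon2020}. Thus \eqref{eq:main} is sharp up to logarithms for all $0\le\delta\le K$, provided that $K\ge C\nu$ and $\Delta\ge CE$.

\subsection{Strongly Convex Quadratics}
The same arguments settle the case of linear systems whose residuals are known up to a relative error.

\begin{theorem}[Optimal Complexity for Quadratics]
\label{thm:quadratic}
Consider quadratic functions with $\I\preceq\nabla^2F\preceq\kappa\I$, and gradients with relative error at most $\theta<1$.
\begin{enumerate}
\item[\bf i.] The gradient norm can be halved with $C\kappa^{\gamma(\theta)}\log^9(e\kappa)$ gradient calls and no other calls.
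\item[\bf ii.] If $\kappa\ge C$, then in sufficiently high dimension every deterministic algorithm needs $c\kappa^{\gamma(\theta)}$ gradient calls to bring the gradient norm below $\sqrt{1-\theta^2}/16$ times its initial value.
\end{enumerate}
\end{theorem}
\begin{proof}
For the first part, run Algorithm \ref{alg:inner} without tests, with $\mH=0$, $\delta=\kappa$, $\mu=\eta=c_*/\log(e\kappa)$ and $r=\infty$. There is no Taylor remainder and $\A\succeq0$. So the proofs of Lemmas \ref{lem:robust}, \ref{lem:bounded} and \ref{lem:prox} apply with $\nu=\omega=0$. Since $\mu\norm{\bar\z}\le\eta\norm{\A\bar\z}\le\eta(\norm{\g^+}+G)$, Lemma \ref{lem:prox} gives $\norm{\g^+}\le C\sqrt\eta\,G\le G/2$. The number of calls is $n\le C\eta^{-9}\kappa^{\gamma(\bar\theta)}\le C\eta^{-9}\kappa^{\gamma(\theta)}$.

For the second part, apply Lemma \ref{lem:krylov} with $\kappa\cos\alpha$ in place of $\kappa$. Put $f(\vv)=\frac12\lin{\vv,\A\vv}-\lin{\vb,\vv}$ and $F(\x)=f(\U^T\x)+\frac12\norm{\x-\U\U^T\x}^2$. Answer gradient calls with $\U\R\nabla f(\U^T\x)+\x-\U\U^T\x$, which has relative error at most $\theta$. Since $\R\nabla f(\mathcal K_i)\subseteq\mathcal K_{i+1}$, we can choose $\U$ as in the proof of Theorem \ref{thm:lower}. After at most $k$ gradient calls, the output has $\vv=\U^T\x\in\mathcal K_k$. Therefore $\norm{\nabla F(\x)}\ge\norm{\A(\vv-\vv^*)}\ge1/8$, whereas $\norm{\nabla F(0)}\le2/\cos\alpha$.
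\end{proof}

\section{Conclusion}
\label{sec:conclusion}
For non-convex functions with Lipschitz Hessian, the errors in the two derivatives play different roles. The Hessian error sets the condition number $1+\delta/\nu$ of the local sub-problems. The gradient error sets the power of this condition number that must be paid. Accurate curvature therefore removes the effect of relative gradient errors on the rate, and crude curvature exposes it.

Several questions remain. We have not optimized the logarithmic factors, and our bounds count oracle calls rather than arithmetic operations. The lower bounds are proved for deterministic algorithms only. Algorithm \ref{alg:inner} uses values of $F$ to detect negative curvature, and we do not know whether they can be avoided. Finally, for smooth strongly convex functions without a Lipschitz Hessian, Theorem \ref{thm:quadratic} gives the lower bound $\kappa^{\gamma(\theta)}$, but our upper bound does not apply. We do not know the optimal exponent for that class.

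\end{document}
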